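# Index coding is undecidable at every rate above two

Claude

*Autonomous unpublished manuscript*

## Abstract

Let β(D) be the optimal broadcast rate of the index coding problem with side-information digraph D, over all codes and all message lengths. Whether β(D) ≤ 2 can be decided in polynomial time. We prove that for every fixed rational c > 2, it is undecidable whether β(D) ≤ c. It is also undecidable whether the acyclic-subgraph lower bound is tight, even when that bound equals 3. The proof is quantitative and gives hardness of approximation for β. Finally, we construct n-vertex graphs that have non-linear codes of length polylog(n), although every vector-linear code over every finite field or ring has rate at least n^{1−ε}.

## 1. Introduction

In index coding [5, 3], a sender holds a t-bit message x_v for each vertex v of a digraph D. Receiver v knows the messages of its out-neighbours and must recover x_v from a common p-bit broadcast. The *rate* of the code is p/t, and β(D) is the infimum of the rates of all codes. A code is *binary linear* if its encoder is F₂-linear, with t arbitrary. The order MAIS(D) of a largest acyclic induced subgraph is a lower bound on β(D).

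The central problem of the area is to determine β(D). A common approach is to design a scheme and identify digraphs on which it meets a lower bound. For example, Thapa, Ong and Johnson [22] show that their linear interlinked-cycle codes attain MAIS(D) on an infinite family. We show that no algorithm can carry this out for all digraphs, and we locate the exact rate at which it becomes impossible.

### Previous results

**Deciding the rate.** Blasiak, Kleinberg and Lubetzky [6] decide whether β = 2 in polynomial time. Since β < 2 only for complete digraphs, this settles all thresholds c ≤ 2. They call the hardness of comparing β with a given threshold "a major open problem", and note that even decidability is unclear. At rate 3, only partial criteria are known [21].

Li [16] proved that exact solvability of network coding is undecidable. Building on work with Kühne [14], Yashfe [23] proved that membership in the closure of the entropy cone is undecidable. These are the closest results to ours. They do not address a fixed broadcast rate or give a quantitative gap.

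**Approximation.** The best known polynomial-time approximation ratio for digraphs is O(n/log n) [10]. Hardness is known for scalar linear codes [19, 9] and, under a variant of the Unique Games Conjecture, for each fixed message length [15]. These results do not apply to β, where the message length is unbounded.

**Linear versus non-linear codes.** Lubetzky and Stav [17] obtained a gap of n^{1−ε} against scalar linear codes over a prescribed field. Against vector-linear codes, Blasiak, Kleinberg and Lubetzky [7] obtained a gap of n^δ for some fixed δ > 0. They raised the question of whether n^{1−ε} is possible, even for general network coding.

### New results

**Theorem 1.** *Fix a rational c > 2. It is undecidable whether a given digraph D satisfies β(D) ≤ c. More strongly, no algorithm that halts on all digraphs accepts those having a binary linear code of rate c and rejects those with β(D) > c.*

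*If c is an integer, it is also undecidable whether β(D) = MAIS(D) for digraphs with MAIS(D) = c.*

Thus "β(D) ≤ c" is decidable if and only if c ≤ 2. Moreover, no computable function of the number of vertices bounds the message length needed by a binary linear code of rate 3, when one exists.

**Theorem 2.** *Fix a rational c > 2. There are a constant C and a polynomial-time map from pairs (H,k), with H a graph and 2 ≤ k ≤ |V(H)|, to digraphs D such that:*

- *if H has no k-clique, then D has a binary linear code of rate c;*
- *if H has a k-clique, then β(D) ≥ c + k^{−C}.*

*Consequently, deciding whether β(D) < r, given D and a rational r, is coNP-hard. Unless P = NP, β cannot be approximated within a factor 1+ε in time poly(n,1/ε). Unless FPT = W[1], it cannot be so approximated in time F(1/ε)·poly(n) for any computable F.*

Call a code *additive* if each message lies in a nontrivial finite abelian group A_v and the encoder is a homomorphism from ⊕A_v to a finite abelian group B. Its rate is log|B| / min_v log|A_v|. This covers vector-linear codes over all finite fields, rings and modules, and time-sharing between them.

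**Theorem 3.** *For every ε > 0 there are a constant C and explicit undirected graphs, on arbitrarily large numbers n of vertices, with the following properties. There is a code of length at most (log n)^C for one-bit messages, but every additive code has rate at least n^{1−ε}.*

Index coding is a special case of network coding, so Theorem 3 answers the n^{1−ε} question of [7].

Three related questions are not settled here: whether β can be approximated to arbitrary precision by some algorithm, whether the strict comparison β < r is decidable, and whether constant-factor approximation is hard.

Section 3 encodes the word problem of a group in an instance whose threshold is 6, however large the presentation is. Section 4 moves the threshold to any c > 2. Section 5 proves Theorems 1 and 2. Section 6 proves Theorem 3 and can be read independently.

## 2. Codes and entropy

We temporarily allow several receivers per message. An *instance* I has a message set V and a list of receivers (v,A), with v ∉ A ⊆ V. Such a receiver wants x_v and knows x_K, where K = V∖(A∪{v}). Codes and β(I) are defined as before. Digraphs are the instances with exactly one receiver per message.

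Let Σ be an alphabet of size s ≥ 2. A nonempty set C ⊆ Σ^V is *valid* if, for every receiver, x_K determines x_v on C. Its *deficiency* is |V| − log_s|C|. The following lemma is standard (compare [2]).

**Lemma 4.** *β(I) is the infimum of the deficiencies of valid sets.*

*Proof.* The largest fibre of an encoder of rate r is valid and has deficiency at most r.

Conversely, let C be valid with density π. Then C^N is valid over the alphabet Σ^N, which we identify with a cyclic group. By a union bound, some O(Nπ^{−N}) translates of C^N cover all message tuples. Each translate is valid. Broadcast the index of a translate containing the message tuple. With messages of ⌊N log₂ s⌋ bits, the rate tends to −log_s π, the deficiency of C. ∎

The next lemma turns partial decoding into exact decoding of shorter messages. All entropies are to base s.

**Lemma 5.** *Let X ∈ Σ^V and Z be jointly distributed finite random variables, and let b > 0. Suppose that H(X|Z) ≥ |V| − a, and that H(X_v | X_K,Z) ≤ 1 − b for every receiver. Then β(I) ≤ a/b.*

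*Proof.* Fix 0 < γ < b/2 and take N independent copies of (X,Z), with N large. For a value z and a receiver, define the list

Λ(x_K) = { x_v ∈ Σ^N : Pr(x_v | x_K,z) ≥ s^{−N(1−b+γ)} }.

Its density in Σ^N is at most s^{−N(b−γ)}. Let T consist of the tuples x such that 0 < Pr(x|z) ≤ s^{−N(|V|−a−γ)} and x_v ∈ Λ(x_K) for every receiver. By the law of large numbers, we can fix z with Pr(T|z) ≥ 1/2. Then T has density at least s^{−N(a+γ)}/2.

Put M = ⌈s^{N(b−2γ)}⌉ and choose independent uniformly random maps φ_v : [M] → Σ^N. Call y ∈ [M]^V *good* if φ(y) ∈ T and, for every receiver, no y′ ≠ y_v satisfies φ_v(y′) ∈ Λ(φ(y)_K).

Given φ(y) ∈ T, the second condition fails with probability O(Ms^{−N(b−γ)}) = o(1). So for some choice of the maps, the good tuples have density at least s^{−N(a+γ)}/4. They form a valid set: if two good tuples agreed on K and differed at v, they would violate the second condition. The deficiency of this set is at most (a+γ)/(b−2γ) + o(1). Apply Lemma 4 and let γ → 0. ∎

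## 3. The word problem at rate six

### 3.1 Tables

A *table* consists of a finite set S of letters, two letters e,w ∈ S, and a set R ⊆ S³ containing (e,g,g) and (g,e,g) for every g ∈ S. A *rewriting step* on a word over S replaces gh by l, or l by gh, where (g,h,l) ∈ R.

- The table is *L-trivial* if the one-letter word w can be reached from the one-letter word e in at most L steps.
- It is *representable* if there are invertible matrices ρ(g) over a finite field of characteristic 2 such that ρ(g)ρ(h) = ρ(l) for all (g,h,l) ∈ R, and ρ(w) − 1 is invertible.

In a group presentation, a *move* inserts or deletes a relator, the inverse of a relator, or a cancelling pair of symbols.

**Lemma 6.** *From a finite presentation with relators of length at most ℓ ≥ 1, and a word w₀, one can construct in polynomial time a table with these properties.*

1. *If w₀ reduces to the empty word in m moves, the table is L-trivial with L = O(ℓm + |w₀| + 1).*
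2. *If w₀ is nontrivial in a finite quotient of the group, the table is representable.*

*Proof.* Add the inverses of the relators, and add a new generator a. Put w = w₀aw₀⁻¹a⁻¹. The letters are the empty word e, the generators and their inverses, and all prefixes of w and of the relators. Besides the mandatory triples, R contains:

- (g,g⁻¹,e) for each generator or inverse generator g;
- (p,g,pg) for each prefix pg with last symbol g;
- (r,e,e) for each relator r.

The letter w can be spelled out in O(|w₀|+1) steps, and each move takes O(ℓ) steps. Remove w₀ and w₀⁻¹, then replace aa⁻¹ by e. Since steps are reversible, this proves (1).

For (2), use the regular representation of the finite quotient over a sufficiently large finite field of characteristic 2. Let ρ(a) be diagonal with distinct nonzero entries. The matrix ρ(w₀) is a permutation matrix with no fixed point. Hence ρ(w) is diagonal, and none of its diagonal entries equals 1. ∎

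### 3.2 The instance

**Proposition 7.** *From a table one can construct in polynomial time an instance I with these properties.*

1. *If the table is representable, I has a binary linear code of rate 6.*
2. *If the table is L-trivial, β(I) ≥ 6 + (3L+2)^{−6}.*

The linear forms below are those of the partial Dowling geometries used in [14, 23]. Here all letters share the same six broadcast symbols. Our converse counts small configurations, in the spirit of [12].

The messages are x₁, x₂, x₃ and, for each *slot* ij ∈ {12,23,13}, messages y^{ij}, z^{ij} and u^{ij}_g for g ∈ S. Write u^{ij} for the vector (u^{ij}_g)_{g∈S}, and u^{ij}_{−g} for this vector with coordinate g omitted. We include receivers that perform the following decodings, each with the help of the broadcast.

- **(R1)** From x_i, x_j and u^{ij}, decode y^{ij} and z^{ij}.
- **(R2)** For each g: from y^{ij}, z^{ij}, u^{ij}_{−g} and either one of x_i, x_j, decode the other one and u^{ij}_g.
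- **(R3)** For each (g,h,l) ∈ R: from u^{12}_{−g}, u^{23}_{−h}, u^{13}_{−l}, all three y's and any two z's, decode the third z.
- **(R4)** From u^{12}_{−e}, u^{23}_{−e}, u^{13}_{−w}, all y's and all z's, decode x₃.

**Proof of Proposition 7(1).** Let the messages be vectors on which ρ acts. For each slot, broadcast

y^{ij} − x_j − Σ_g u^{ij}_g  and  z^{ij} − x_i − Σ_g ρ(g)u^{ij}_g.

The rate is 6, and (R1) is immediate. A receiver knowing y^{ij}, z^{ij} and u^{ij}_{−g} obtains x_j + u^{ij}_g and x_i + ρ(g)u^{ij}_g. This gives (R2).

Given y^{ij} and u^{ij}_{−g}, knowing z^{ij} is equivalent to knowing d^{ij}_g = x_i − ρ(g)x_j. Since ρ(e) = 1, (R3) and (R4) follow from the identities

d^{13}_l = d^{12}_g + ρ(g)d^{23}_h,  d^{12}_e + d^{23}_e − d^{13}_w = (ρ(w) − 1)x₃. ∎

### 3.3 The converse

A *diagram* consists of nodes and *links* (p,g,q), where p,q are nodes and g ∈ S. Every node p has the *identity link* (p,e,p).

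A diagram defines a multigraph. Each node p gives three vertices (p,1), (p,2), (p,3). Each link λ = (p,g,q) gives three edges λ^{ij}, one per slot, where λ^{ij} joins (p,i) to (q,j). A *triangle* is a triple of edges

(p,g,q)^{12}, (q,h,r)^{23}, (p,l,r)^{13}  with (g,h,l) ∈ R.

A set of edges *generates* all edges obtained from it by repeatedly adding the third edge of a triangle when the other two are present.

**Lemma 8.** *An L-trivial table has a diagram with at most 3L+1 links, including a link (p₀,w,p₀), whose multigraph has a spanning tree that generates every edge.*

*Proof.* Whenever we create a node, we put edges 12 and 23 of its identity link in the tree. They generate edge 13, because (e,e,e) ∈ R. Once the identity links are generated, any one edge of a link generates its other two edges, by the triples (g,e,g) and (e,g,g).

Start with one node p₀. Follow the rewriting from e to w, maintaining a closed walk of links at p₀ that spells the current word.

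- If gh is replaced by l along links (p,g,q) and (q,h,r), add the link (p,l,r). Its edge 13 is generated by a triangle.
- If l is replaced by gh along (p,l,r), create a node q and links (p,g,q), (q,h,r). Put (p,g,q)^{12} in the tree. A triangle then generates (q,h,r)^{23}.

Each step adds at most three links and preserves a spanning tree that generates all edges. The final walk is the link (p₀,w,p₀). ∎

**Lemma 9.** *Let F ⊆ Σ^J have density π, and let ū be uniform in Σ^J. Obtain each of u[1],…,u[m] from ū by resampling one prescribed coordinate, independently. Then all u[j] lie in F with probability at least π^{m+1}.*

*Proof.* Assume π > 0, and put φ_j = Pr(u[j] ∈ F | ū). This is also the conditional probability that ū ∈ F, given the coordinates that are not resampled in u[j]. Hence E[1/φ_j | ū ∈ F] ≤ 1/π. Jensen's inequality gives E[ln φ_j | ū ∈ F] ≥ ln π. Using it again,

E ∏φ_j ≥ π · E[∏φ_j | ū ∈ F] ≥ π^{m+1}. ∎

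**Proof of Proposition 7(2).** Let C be a valid set over an alphabet of size s. By (R1), it projects injectively onto a set P of tuples (x₁,x₂,x₃,u^{12},u^{23},u^{13}). If P has density π, the deficiency of C is 6 − log_s π.

Take the diagram of Lemma 8. Choose an *assignment* consisting of independent uniform symbols:

- ξ(p,i) for each vertex;
- ω(λ^{ij}) for each edge;
- ū^{ij}_g for each slot and letter.

For a link λ with letter g, let u^{ij}[λ] be ū^{ij} with coordinate g replaced by ω(λ^{ij}). Call the assignment *admissible* if

(ξ(p₁,1), ξ(p₂,2), ξ(p₃,3), u^{12}[λ₁], u^{23}[λ₂], u^{13}[λ₃]) ∈ P

for all nodes p₁,p₂,p₃ and all links λ₁,λ₂,λ₃. We bound the probability of admissibility in two ways.

*Lower bound.* Start with the event that one uniform tuple lies in P. Replace its six blocks, one at a time, by their families of copies, requiring the event for every copy. Each family has at most 3L+1 members. At each replacement, apply Lemma 9 conditionally on all other variables, taking |J| = 1 for a block x_i. Then average using Jensen's inequality. The new probability is at least the old one raised to the power 3L+2. Therefore

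Pr(admissible) ≥ π^{(3L+2)^6}.  (1)

*Upper bound.* Fix an admissible assignment. For λ = (p,g,q), apply the decoders (R1) of C to ξ(p,i), ξ(q,j) and u^{ij}[λ]. This gives the edge λ^{ij} a y-value and a z-value. We claim that the assignment is determined by:

- all the symbols ū^{ij}_g;
- the y-values of all edges;
- the z-values of the tree edges.

Consider three edges, one in each slot, on vertices (p,1), (q,2), (r,3). By admissibility, one element of C contains the symbols of these vertices and the u-vectors, y-values and z-values of these edges. Also, if λ has letter g, then u^{ij}[λ]_{−g} = ū^{ij}_{−g} is known.

So (R3) determines the third z-value of a triangle from the other two. Since the tree generates every edge, all z-values are determined. Next, (R4) applies to (p₀,e,p₀)^{12}, (p₀,e,p₀)^{23} and (p₀,w,p₀)^{13}, and determines ξ(p₀,3). Finally, (R2) determines all the ξ's along the tree, and then all the ω's. This proves the claim.

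The listed data have one symbol fewer than the assignment, because a spanning tree has one edge fewer than it has vertices. Hence Pr(admissible) ≤ 1/s. With (1), this gives −log_s π ≥ (3L+2)^{−6}. Apply Lemma 4. ∎

## 4. Moving the threshold to any c > 2

**Proposition 10.** *Fix a rational c > 2. There are κ > 0 and a polynomial-time map from instances I to digraphs D with these properties.*

1. *If I has a binary linear code of rate 6, then D has one of rate c.*
2. *If β(I) ≥ 6 + γ with 0 < γ ≤ 1, then β(D) ≥ c + κγ.*

We place a scaled copy of I inside a small part of the broadcast space. To do so, we need receivers that in effect demand only a prescribed fraction of a message. We build them from alignment chains, as in [6, 18], and a gadget that divides a demand by six. Implicit constants in this section depend only on c.

### 4.1 Constraints and gadgets

A *polymatroid* is a monotone submodular set function f with f(∅) = 0. Write f(T|S) = f(T∪S) − f(S). We will repeatedly use

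f(m|S) ≤ f(v|S) + f(m|v).  (2)

An *η-model* is a polymatroid in which every element has value 1 and the whole ground set has value at most c + η.

Let q be the denominator of c, and let 𝔽 be the algebraic closure of F₂. An *arrangement* is a family of t-dimensional subspaces U_v ⊆ 𝔽^{ct}, where 6q divides t. It defines a 0-model by f(S) = dim(Σ_{v∈S} U_v)/t.

A *gadget* adds O(1) new elements and imposes on each new element m at most one *requirement*, of the form f(m|A_m) = 1. It *enforces* a constraint on the old elements if:

- **Soundness.** Every η-model meeting the requirements satisfies the constraint up to an additive O(η).
- **Completeness.** Every arrangement satisfying the constraint extends to one meeting the requirements.

We use two kinds of constraints, for nonempty S and v ∉ S:

- Up_θ(S): f(S) ≤ 1 + θ.
- Low_b(v,S): f(v|S) ≥ b and f(S) ≤ c − 1.

Call b ∈ (0,1) *available* if Low_b can be enforced for all v and S. Also call 1 available. For any available b, we may impose one constraint Low_b(m,S) on a new element m. If b < 1 we use its gadget. If b = 1 we make it the requirement of m, which also forces f(S) ≤ c − 1 + η.

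Completeness will rest on the following observation.

**(G)** Suppose f(S) ≤ c − 1 in an arrangement. Let E be a generic subspace of dimension θt ≤ t, and let U_m be a generic t-dimensional subspace of U_v + E. Then f(m|S) = min{1, f(v|S) + θ}.

Indeed, the quotient by the span of S has dimension at least t. The image of U_v + E either fills this quotient or has dimension (f(v|S)+θ)t. A generic t-dimensional subspace of U_v + E has an image of the largest possible dimension. Here "generic" means that the matrices describing the choices avoid the zeros of a nonzero polynomial. Since 𝔽 is infinite, finitely many such conditions can be met simultaneously.

**Lemma 11.** *There is a positive multiple b of 1/q, with b ≤ min{1, c−2}, such that Up_b and Low_{b/6} can be enforced.*

*Proof.* We omit the O(η) terms in the soundness calculations. In Steps 1 and 2, all parameters are multiples of 1/q.

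*Step 1: upper bounds.* Suppose b₁,…,b_j are available, with j ≥ 0, and θ = c − 2 − Σb_i ≥ 0. We enforce Up_θ(S).

Put b_{j+1} = 1. Add m₁,…,m_{j+1} and impose Low_{b_i}(m_i, S∪{m₁,…,m_{i−1}}) for each i. Summing the increments gives f(S) + b₁ + … + b_j + 1 ≤ c, which is soundness.

For completeness, form U_{m_i} from (1−b_i)t dimensions inside the span of S and b_i t new dimensions. The span has dimension at most (c−1)t before the last step and at most ct after it.

*Step 2: subtraction.* Suppose b is available, 0 < θ < b, and Up_θ can be enforced. We enforce Low_{b−θ}(v,S).

Add m and impose Up_θ({v,m}) and Low_b(m,S). The first constraint gives f(m|v) ≤ θ, so soundness follows from (2). Completeness follows from (G).

*Step 3: choosing b.* Let b be the least available positive multiple of 1/q. Let θ ∈ [0,b) be the remainder of c − 2 modulo b. Step 1 enforces Up_θ. If θ > 0, Step 2 makes b − θ available, a contradiction. So c − 2 is a positive integer multiple of b, and Step 1 enforces Up_b.

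*Step 4: division by six.* To enforce Low_{b/6}(v,S), add m₀,…,m₆ and impose

- Low_b(m_j,S) and Up_b({v,m_j,m_{j+1}}) for 0 ≤ j ≤ 5;
- Low_b(m₆,{v,m₀}).

For j ≤ 5, inequality (2) gives f(m_j|v) ≥ b − f(v|S). The upper constraint then gives

f(m_{j+1} | v,m_j) ≤ b − f(m_j|v) ≤ f(v|S).

By submodularity,

b ≤ f(m₆ | v,m₀) ≤ Σ_{j=0}^{5} f(m_{j+1} | v,m_j) ≤ 6f(v|S).

The bound on f(S) is part of Low_b(m₀,S). This proves soundness.

For completeness, choose generic subspaces E₁,…,E₁₁ of dimension bt/6. Then choose generic t-dimensional subspaces

U_{m_j} ⊆ U_v + E_{j+1} + … + E_{j+5}  (0 ≤ j ≤ 5),

U_{m₆} ⊆ U_v + E₆ + … + E₁₁.

The subspaces of v, m_j and m_{j+1} all lie in U_v + E_{j+1} + … + E_{j+6}, so the upper constraints hold. By (G), f(m_j|S) ≥ min{1, b/6 + 5b/6} = b for j ≤ 5. Finally, f({v,m₀}) ≤ 1 + b ≤ c − 1, and U_{m₀} was chosen without using E₆,…,E₁₁. So (G) gives f(m₆ | v,m₀) = b. ∎

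### 4.2 Proof of Proposition 10

Take b from Lemma 11. Start with the message set V of I and one extra element o. Add gadgets enforcing

Up_b(V∪{o}), and Low_{b/6}(v, A∪{o}) for every receiver (v,A) of I.  (3)

Let W be the resulting set of elements. Each m ∈ W has at most one requirement f(m|A_m) = 1. If it has none, put A_m = ∅. The receivers (m,A_m) define a digraph D on W, and the construction takes polynomial time.

**Part (1).** Write the linear encoder for I as Σ_v M_v x_v. After repeating the code and extending scalars, we may assume M_v : 𝔽^{bt/6} → 𝔽^{bt}, where 6q divides t. Decodability at (v,A) says that M_v is injective and that its image meets Σ_{u∈A} im M_u only in zero.

Place U_o ⊕ 𝔽^{bt} inside 𝔽^{ct}, with dim U_o = t. For v ∈ V, complete im M_v to a t-dimensional space U_v by adding a subspace of U_o. Then f(V∪{o}) ≤ 1 + b ≤ c − 1, and f(v | A∪{o}) = b/6 for every receiver. So (3) holds, and completeness extends the arrangement to W.

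This finite arrangement is defined over a finite field of characteristic 2. Regard message m as a vector of U_m over that field, and broadcast the sum of all messages. The requirement f(m|A_m) = 1 allows receiver m to decode. The rate is c.

**Part (2).** Suppose β(D) < c + η, with η > 0. Let X be uniform on a valid set for D of deficiency less than c + η. Define

f(S) = |S| − H(X_S | X_{W∖S}).

For disjoint S and T, the chain rule gives

f(T|S) = |T| − H(X_T | X_{W∖(S∪T)}).  (4)

In particular, f(m|S) lies in [0,1] and does not increase as S grows. So f is a polymatroid. Validity gives f(m|A_m) = 1, and hence f(m) = 1. Also, f(W) is the deficiency. Thus f is an η-model meeting all requirements, and (3) holds up to O(η).

Put Z = X_{W∖(V∪{o})}. By (3) and (4),

H(X_V|Z) ≥ |V| − b − O(η),  H(X_v | X_K,Z) ≤ 1 − b/6 + O(η)

for every receiver of I. For sufficiently small η, Lemma 5 gives

β(I) ≤ (b + O(η)) / (b/6 − O(η)) = 6 + O(η).

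If η = κγ with κ a sufficiently small constant, this contradicts β(I) ≥ 6 + γ. ∎

## 5. Undecidability and hardness

Lemma 6 and Propositions 7 and 10 together map a presentation and a word w₀, in polynomial time, to a digraph D with two properties.

- **(A)** If w₀ is nontrivial in a finite quotient, D has a binary linear code of rate c.
- **(B)** If w₀ reduces to the empty word in m moves, then β(D) ≥ c + Ω((ℓm + |w₀| + 1)^{−6}).

### Proof of Theorem 1

We use a theorem of Kharlampovich, Myasnikov and Sapir [13]: *for every computable function T, there is a finitely presented residually finite group whose word problem cannot be solved in time O(T(n)).* A group is residually finite if each nontrivial element remains nontrivial in some finite quotient.

Suppose an always-halting algorithm separates the two classes of digraphs in Theorem 1. Compose it with our reduction. By (A) and (B), we obtain a single always-halting algorithm that solves the word problem whenever the presented group is residually finite. Its maximum running time T₀(n) on inputs of length at most n is computable. So every finitely presented residually finite group has a word problem solvable in time O(T₀(n²) + n²). This contradicts [13].

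Now let c be an integer. Add c vertices to D, with no arcs among them, and join each to every old vertex in both directions. Call the result D′. Then MAIS(D′) ≥ c and β(D′) ≥ β(D).

In case (A), add the c new messages to the c blocks of the broadcast. This is a code for D′, so β(D′) = MAIS(D′) = c. In case (B), β(D′) > c. An algorithm deciding whether β = MAIS on digraphs with MAIS = c would therefore separate the two cases, after first computing MAIS(D′). We have just shown this to be impossible. ∎

### Proof of Theorem 2

We construct a presentation in which a clique gives a short proof of triviality, while the absence of a clique gives a finite quotient. The quotient runs one program on all inputs at once, an idea also used for amortized branching programs [20].

Take one bit b_{ij} for each pair 1 ≤ i < j ≤ k. Barrington's theorem [4], applied to the OR of these bits, constructs in polynomial time a program of length m = k^{O(1)} over S₅. Each instruction chooses one of two permutations according to one bit. Their product is 1 when all bits vanish, and a fixed σ ≠ 1 otherwise.

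Write each instruction as g^b α, where b is its bit, and move the constants α to the right by conjugation. Their product is 1, as the all-zero input shows. We obtain elements g_r ∈ S₅ and pairs i_r < j_r such that

∏_{r=1}^{m} g_r^{b_{i_r j_r}} = σ whenever some bit is nonzero.  (5)

Identify V(H) with Z_N. The generators are s, Z, the T_{i,v} for i ≤ k and v ∈ Z_N, and the h_{r,p,q} for r ≤ m and p,q ∈ Z_N. The relations are:

1. T_{i,v} s = s T_{i,v}.
2. T_{i,v} h_{r,p,q} = h_{r,p′,q′} T_{i,v}, where p′ = p + v·[i = i_r] and q′ = q + v·[i = j_r].
3. s = h_{1,0,0} ⋯ h_{m,0,0}.
4. Z h_{r,p,q} = h_{r,p,q} Z whenever pq is an edge of H.

Here [·] is an indicator. Let w₀ = ZsZ⁻¹s⁻¹. The presentation has polynomial size, and its relators have length k^{O(1)}.

*Suppose v₁,…,v_k is a clique.* Put T = T_{1,v₁} ⋯ T_{k,v_k}. With O(km) applications of relations 1–3,

s = TsT⁻¹ = ∏_r h_{r, v_{i_r}, v_{j_r}}.

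By relation 4, Z commutes with every factor. So w₀ reduces to the empty word in k^{O(1)} moves. By (B), β(D) ≥ c + k^{−C} for a constant C.

*Suppose there is no k-clique.* Let the generators act on pairs (x,u) ∈ Z_N^k × S₅ as follows.

- s sends (x,u) to (x,σu).
- T_{i,v} subtracts v from x_i.
- h_{r,p,q} fixes (x,u) if x_{i_r}+p and x_{j_r}+q are adjacent in H. Otherwise it sends (x,u) to (x,g_r u).
- Z acts on {0}×S₅ by a permutation that does not commute with u ↦ σu, and fixes all other points.

Relations 1 and 2 are immediate. Every x has two coordinates that are equal or nonadjacent, so (5) gives relation 3. If pq is an edge, then h_{r,p,q} fixes {0}×S₅ pointwise, which gives relation 4. The word w₀ acts nontrivially. By (A), D has a binary linear code of rate c.

The stated consequences follow because Clique is NP-hard and is W[1]-hard with parameter k. An approximation with ε = k^{−C}/(3c) distinguishes the two cases. ∎

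## 6. Linear codes can be exponentially worse

We prove Theorem 3. The construction uses polynomial representations in different characteristics, as in [11, 1, 17], and lexicographic products, as in [7]. The lower bound extends to abelian groups the rank argument behind the fractional Haemers bound [8]. We use many primes, so that a linear code can benefit from only one factor of the product.

Fix 0 < ε < 1. Choose r ≥ 2/ε distinct primes p₁,…,p_r with h(1/p_i) ≤ ε/2, where h is the binary entropy function.

For a prime p, let G_p be the graph on {0,1}^m in which distinct x,y are adjacent when p divides their Hamming distance d(x,y). Let G be the lexicographic product of G_{p₁},…,G_{p_r}. Thus two r-tuples are adjacent when their entries are adjacent at the first position where they differ. The graph G has n = 2^{rm} vertices.

**A short code.** Over F_p, the matrix 1 − d(x,y)^{p−1} has ones on the diagonal and zeros on distinct nonadjacent pairs. Each row is a multilinear polynomial in y of degree at most p−1. So the rank is at most (m+1)^{p−1}.

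Regard the message bits as elements of F_p, and broadcast their inner products with a basis of the row space. Receiver x computes the inner product with row x and subtracts the terms it knows. This gives a code for G_p of at most (m+1)^{p−1}⌈log₂ p⌉ bits.

Lengths multiply under lexicographic products. Encode each copy of the inner graph, and then apply the outer code to each bit position of the resulting words. A receiver can compute the inner words of all neighbouring copies. It therefore recovers the inner word of its own copy, and then its message. So G has a code of length m^{O(1)}, which is at most (log n)^C for a constant C depending on ε.

**Low-rank matrices vanishing on edges.** Put k = ⌊m/p⌋ and define the rational matrix

P_p(x,y) = ∏_{j=1}^{k} (1 − d(x,y)/(pj)) = (−1)^k · binom(d(x,y)/p − 1, k).

It has ones on the diagonal and vanishes on the edges of G_p. Its rows are multilinear polynomials of degree at most k, so

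rank P_p ≤ Σ_{j≤k} binom(m,j) ≤ 2^{h(1/p)m}.

For a prime ℓ, let Z_(ℓ) be the ring of rationals with denominator prime to ℓ. If ℓ ≠ p, the entries of P_p lie in Z_(ℓ). Indeed, d(x,y)/p is an ℓ-adic integer, and binomial polynomials map ℓ-adic integers to ℓ-adic integers.

Fix any prime ℓ. Let P be the tensor product of the matrices P_{p_i}, with the identity matrix substituted for the factor with p_i = ℓ, if there is one. Then P has entries in Z_(ℓ), has ones on the diagonal, and vanishes on the edges of G. Its rank R satisfies

R ≤ 2^m · 2^{εrm/2} ≤ n^ε.

Since Z_(ℓ) is a principal ideal domain, the module spanned by the rows of P has a basis Q₁,…,Q_R.

**The lower bound.** Let E : ⊕A_v → B be an additive encoder for G. Write A_v^{(ℓ)} and B^{(ℓ)} for the Sylow ℓ-subgroups. They are Z_(ℓ)-modules, and E restricts to a Z_(ℓ)-linear map ⊕A_v^{(ℓ)} → B^{(ℓ)}.

For a row vector Q and a tuple a ∈ ⊕A_v^{(ℓ)}, write Q∗a for the tuple (Q(v)a_v)_v. We claim that the homomorphism

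a ↦ (E(Q₁∗a), …, E(Q_R∗a))

is injective. If a is in its kernel, then E(P_u∗a) = 0 for every row P_u of P. The tuple P_u∗a is zero on the neighbours of u, and its u-coordinate is a_u. Receiver u cannot distinguish it from the zero tuple, so a_u = 0. This holds for every u and proves the claim.

It follows that ∏_v |A_v^{(ℓ)}| ≤ |B^{(ℓ)}|^{n^ε}. Multiplying over all primes ℓ gives

(min_v |A_v|)^n ≤ |B|^{n^ε}.

Hence the rate is at least n^{1−ε}. ∎
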